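\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,esint,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Singular solutions to boundary obstacle problems]
{Singular solutions to boundary obstacle problems for elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35J88, 35B65, 74M15}
\keywords{Boundary obstacle problems, Signorini's problem, elliptic systems,
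singular solutions}

\begin{document}

\begin{abstract}
Solutions to scalar boundary obstacle problems have H\"older continuous
gradients, and so do the solutions to Signorini's problem for isotropic elastic
bodies. For general elliptic systems in three or more variables, little is known
beyond the square integrability of the second derivatives.

We show that this $H^2$ regularity is optimal, already in the class of linear
systems with constant coefficients and zero obstacle. In dimension three we
construct, for every $\alpha>1/2$, a solution which is not $C^{0,\alpha}$. In
dimension five we construct unbounded solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the regularity of the solutions to the vectorial
variational inequality
\begin{equation}\label{e.vi}
\int_{B_1^+}\langle \mathbb A\nabla u,\nabla v-\nabla u\rangle\ge0
\qquad\forall\,v\in\mathcal K .
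\end{equation}
Here $B_1^+$ is the unit half ball of $\R^{n+1}_+=\{(x,z):x\in\R^n,\ z>0\}$, with
flat part $B_1'$, and $u$ belongs to the convex set
\[
\mathcal K:=\big\{v\in H^1(B_1^+;\R^m)\;:\;v=g\ \text{ on }\de B_1^+\setminus B_1',
\quad v^1\ge0\ \text{ on }B_1'\big\}
\]
for some boundary value $g$. We work under the strongest natural hypothesis:
\begin{itemize}
\item[(H)] $\mathbb A$ is a constant, symmetric and positive definite operator
on $m\times(n+1)$ matrices.
\end{itemize}
Thus $u$ is the unique minimizer in $\mathcal K$ of a uniformly convex quadratic
energy. The model for \eqref{e.vi} is Signorini's problem for an elastic body
resting on a rigid foundation, for which existence was proved by Fichera
\cite{Fi} without any assumption of isotropy.

\medskip

In the scalar case $m=1$ the solutions are $C^{1,\alpha}$ by Caffarelli
\cite{Ca}, and $C^{1,1/2}$ by Athanasopoulos and Caffarelli \cite{AC}. The
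H\"older continuity of the gradient does not depend on any special structure of
the equation. Building on the work of Frehse \cite{Fr} and Ural'tseva, Di Fazio
and Spadaro \cite{DS} proved it for Lipschitz solutions to general quasi-linear
boundary obstacle problems. The exponent $1/2$ was then reached for a class of
nonlinear energies by Abbatiello, Andreucci and Spadaro \cite{AAS}.

For systems, difference quotients show that $u\in H^2(B_{1/2}^+)$, and in two
variables the solutions to Signorini's problem are $C^{1,\alpha}$; see
Kinderlehrer \cite{Ki}. In higher dimension the continuity of the gradient is
known in cases where a scalar structure is available. Arkhipova and Ural'tseva
\cite{AU} proved it for diagonal systems, in which the same scalar operator acts
on all the components. For the isotropic Lam\'e system it is due to Schumann
\cite{Sc}, and the optimal $C^{1,1/2}$ regularity to Andersson \cite{An}. That
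problem reduces to the obstacle problem for the half Laplacian, as shown by
R\"uland and Shi \cite{RS}. For a general system in three or more variables it
has been open, to our knowledge, whether the solutions are $C^1$, or even
Lipschitz.

\medskip

We answer this question in the negative. A function of three variables which
scales with degree $\kappa$ can be in $H^2$ only if $\kappa>1/2$ (constants
aside), and in five variables the threshold is $-1/2$. Our main result is that
solutions come arbitrarily close to both thresholds.

\begin{theorem}\label{t.1}
Let $\kappa\in(1/2,1)$ and $n+1\in\{3,5\}$. There exist $m\in\mathbb N$, a tensor
$\mathbb A$ satisfying {\rm(H)}, a number $q>1$ and a map
$u\in H^1_{\rm loc}(\overline{\R^{n+1}_+};\R^m)$ which solves \eqref{e.vi}, such
that $u^1\not\equiv0$ on $B_1'$ and
\begin{itemize}
\item[(i)] $u(qx,qz)=q^{\kappa}\,u(x,z)$, if $n+1=3$;
\item[(ii)] $u(qx,qz)=q^{\kappa-1}\,u(x,z)$, if $n+1=5$.
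\end{itemize}
\end{theorem}

\begin{corollary}\label{c.1}
\begin{itemize}
\item[(i)] Let $n+1\ge3$, $\alpha>1/2$ and $s>2$. There is a system satisfying
{\rm(H)} with a solution to \eqref{e.vi} which belongs to none of the spaces
$C^{0,\alpha}$, $H^s$, $W^{2,s}$ on $B_{1/2}^+$.
\item[(ii)] If $n+1\ge5$, there is a system satisfying {\rm(H)} with a solution
to \eqref{e.vi} which is unbounded in $B_{1/2}^+$.
\item[(iii)] In some dimension $d$ there is a constant, positive definite
elasticity tensor for which Signorini's problem in $B_1^+\subset\R^d$, with a
flat foundation and no body forces, has a solution which is unbounded in
$B_{1/2}^+$.
\end{itemize}
\end{corollary}

In dimension three $H^2$ embeds into $C^{0,1/2}$. Hence $1/2$ is the best
H\"older exponent, for $u$ itself and not for its gradient, which is valid for
all systems. Likewise the contact pressure is always in $L^4$, by the trace
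theorem, while in our example it is not in $L^{2/(1-\kappa)}$.

The systems in Theorem \ref{t.1} (i) are very simple. After a linear change of
the unknowns they consist of $m$ uncoupled equations $\div(A_j\nabla u^j)=0$,
which interact only through the constraint $u^1+\dots+u^m\ge0$. If the matrices
$A_j$ were equal, the solution would be $C^{1,1/2}$.

Singular solutions to elliptic problems without a maximum principle go back to
De Giorgi \cite{DG} and others, and Maz'ya and Nazarov \cite{MN} found them for
an operator with constant coefficients at the vertex of a cone. In those examples
the coefficients or the domain are singular. Here all the data are analytic, and
the singularity is generated by the contact set.

\medskip

As in \cite{Sc,RS}, we pass to a scalar obstacle problem on the boundary. In
dimension three the constrained component is the potential of the contact
pressure with respect to a kernel $G$ of degree $-1$ on $\R^2$. Our kernels are
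positive and positive definite, but their inverses lack the maximum principle on
which the theory of nonlocal obstacle problems \cite{CRS} rests. For related
anisotropic kernels of Coulomb type, Bullion-Gauthier and Xiao \cite{BX} recently
proved that equilibrium measures have $L^2$ densities.

We construct the kernel and the pressure together. The pressure lives on small
islands, placed in geometric progression along finitely many rays, and the
angular part of $G$ is a Riesz product (see \cite[Chapter V]{Zy}). As the ratio
of the progression tends to $1$, the oscillating part of the action of the ray of
slope $b$ on the ray of slope $a$, through the lines of slope $t$, takes the form
\[
c_a(t)\,\overline{c_b(t)}\,|b-t|^{-1-2\kappa},
\]
with amplitudes $c_a$ at our disposal. The rays which make a small angle $\theta$
with these lines can therefore reverse the sign of the total field using an
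amplitude of size $\theta^{1+2\kappa}$, and this creates potential wells on all
the other rays. To do so, their own islands must be confined to a fraction
$\theta$ of a period, and at this distance a well rises by $\theta^2$. The
construction closes if $\theta^{1+2\kappa}\ll\theta^2$, that is, if $\kappa>1/2$.
The five-dimensional example comes from an odd version of the same construction,
through the classical correspondence $f(|\xi|)/|\xi|$ between odd functions on
$\R$ and radial functions on $\R^3$.

\medskip

The number $m$, and with it the dimension $d$ in Corollary \ref{c.1} (iii), is
large and not explicit. We do not decide whether such singularities occur for the
three equations of anisotropic elasticity in $\R^3$. Theorem \ref{t.1} shows that
a regularity proof in that case would have to use more than ellipticity and
convexity.

\section{Preliminaries}

\subsection{Notation and reduction to the plane}
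We fix $\kappa\in(1/2,1)$ and a sign $\iota\in\{1,-1\}$. The choice $\iota=1$
leads to dimension three, and $\iota=-1$ to dimension five. We set
\[
[s]^\alpha:=\begin{cases}|s|^\alpha& s>0,\\ \iota\,|s|^\alpha& s<0,\end{cases}
\qquad [0]^\kappa:=0,\qquad \ee(s):=\exp(2\pi i s),
\]
so that $[st]^\alpha=[s]^\alpha[t]^\alpha$ and
$[s]^\alpha[s]^\beta=|s|^{\alpha+\beta}$. For $x=(x_1,x_2)\in\R^2$ we write
$\bar x=(x_1,-x_2)$, and we call $x_2/x_1$ the slope of $x$.

A \emph{kernel} is a smooth function $G\ge0$ on $\R^2\setminus\{0\}$, homogeneous
of degree $-1$, with $G(-x)=G(\bar x)=G(x)$. It is \emph{admissible} if it is a
finite sum
\begin{equation}\label{e.adm}
G(x)=\sum_{j}\langle K_jx,x\rangle^{-1/2},
\end{equation}
where the matrices $K_j$ are symmetric and positive definite and $K_1$ is a
multiple of the identity. A positive measure $\mu$ has \emph{finite energy} if
$\iint|x-y|^{-1}d\mu\,d\mu<\infty$.

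Theorem \ref{t.1} is deduced in Section \ref{s.ext} from the following planar
statement.

\begin{theorem}\label{t.plane}
There exist an admissible kernel $G$, a group $\Gamma=\{\pm q^k:k\in\Z\}$ with
$q>1$, a compact set $D\subset\{x_1>0\}$ whose dilates $\rho D$, $\rho\in\Gamma$,
are pairwise disjoint, and a positive measure $\mu\neq0$ on $D$, of finite energy
and invariant under $x\mapsto\bar x$, such that the function
\begin{equation}\label{e.U}
U(x):=\sum_{\rho\in\Gamma}[\rho]^{1+\kappa}\int\big(G(x-\rho y)-G(\rho y)\big)\,d\mu(y)
\end{equation}
satisfies
\[
U=0\quad\mu\text{-a.e.},\qquad U\ge0\quad\text{a.e.\ in }D,\qquad
U>0\quad\text{in }\{x_1>0\}\setminus\bigcup_{\rho\in\Gamma}\rho D .
\]
\end{theorem}

For $x\ne0$ the terms of \eqref{e.U} are $O(|\rho|^{\kappa})$ as $\rho\to0$ and
$O(|\rho|^{\kappa-1})$ as $\rho\to\infty$. Hence the series converges, and $U$ is
smooth away from the origin and the sets $\rho D$. Moreover,
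\begin{equation}\label{e.sym}
U(\rho x)=[\rho]^\kappa U(x)\quad\forall\,\rho\in\Gamma,\qquad U(\bar x)=U(x),
\qquad U(-x_1,x_2)=\iota\, U(x).
\end{equation}

\subsection{Approximation by admissible kernels}
We identify a kernel with its restriction to $\Sp^1$.

\begin{lemma}\label{l.approx}
Let $\mathcal F$ be a family of kernels which is compact in $C^2(\Sp^1)$, and let
$s>0$. There is a continuous map $\mathcal F\ni H\mapsto\tilde H\in C^2(\Sp^1)$
such that $\tilde H$ is admissible, $\tilde H\ge H$ and
$\|\tilde H-H\|_{C^2(\Sp^1)}\le s$.
\end{lemma}

\begin{proof}
We view $H$ as an even $\pi$-periodic function of the angle $\phi$. Let
$k_\lambda(\phi)=c_\lambda(\sin^2\phi+\lambda^2\cos^2\phi)^{-1/2}$, with
$\int_0^\pi k_\lambda=1$. As $\lambda\downarrow0$ we have $c_\lambda\to0$, so
$k_\lambda$ is an approximate identity and $H*k_\lambda\to H$ in $C^2$, uniformly
on $\mathcal F$. For fixed $\lambda$, the Riemann sums
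\[
\frac\pi N\sum_{j=1}^N H\Big(\frac{\pi j}N\Big)\,k_\lambda\Big(\phi-\frac{\pi j}N\Big)
\]
are even and converge to $H*k_\lambda$ in $C^2$, uniformly on $\mathcal F$. Each
nonzero summand has the form $\langle Kx,x\rangle^{-1/2}$. We choose $\lambda$
and $N$ so that the total error is at most $s/2$, and we add the constant $s/2$.
\end{proof}

\section{Construction of the kernel}\label{s.kernel}

The construction depends on a small number $\theta\in(0,1/20)$, which is chosen
in terms of $\kappa$ only, and on a large number $\tau$, which is chosen last.
The letters $c,C$ denote positive constants which depend only on $\kappa$. We set
\[
\eps:=\theta^{1+2\kappa},\qquad \gamma:=36/\theta,\qquad
\DD:=\{X\in\R^2:|X|\le\theta/20\}.
\]
The assumption $\kappa>1/2$ enters through the fact that $\eps/\theta^2\to0$ as
$\theta\to0$.

\subsection{The wells}
Let $I_j:=[j-\theta,j+\theta]$ for $j\in\{\pm1,\pm2\}$, and let $I$ be the union
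of these four intervals. We only consider rays whose slope $a$ satisfies
$|a-j|\le3\theta$ for one of these values $j=j(a)$. Then
$1/2\le|a-t|\le5$ for $t\in I\setminus I_{j(a)}$. For $X\in\R^2$ we define
\[
\ell_a(t,X):=X_1+\frac{X_2}{a-t},\qquad
W_a(X):=\frac1{2\theta}\int_{I\setminus I_{j(a)}}\big(1-\cos2\pi\ell_a(t,X)\big)\,dt .
\]

\begin{lemma}\label{l.well}
If $|X_1|\le1/2$, then $c\min\{|X|^2,\theta^2\}\le W_a(X)\le C|X|^2$.
\end{lemma}

\begin{proof}
The upper bound follows from $|\ell_a|\le3|X|$. If $|X_2|\le1/8$, then
$|\ell_a|\le3/4$ and so $1-\cos2\pi\ell_a\ge c\,\ell_a^2$. If $t,t'$ lie in two
different intervals of $I\setminus I_{j(a)}$, then
$|(a-t)^{-1}-(a-t')^{-1}|\ge1/50$, whence
$\ell_a(t,X)^2+\ell_a(t',X)^2\ge c|X|^2$. This gives $W_a(X)\ge c|X|^2$.

If $|X_2|\ge1/8$, we use that $|X_2|/25\le|\de_t\ell_a|\le4|X_2|$. Changing
variables, $W_a(X)$ is at least a fixed multiple of the mean of $1-\cos2\pi s$
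over an interval of length at least $\theta/100$. This mean is at least
$c\,\theta^2$.
\end{proof}

\subsection{Choice of the rays}
We introduce the homogeneous functions
\[
R_t(x):=[x_2-tx_1]^\kappa,\qquad
\Theta(x):=[x_1+x_2]^\kappa+[x_1-x_2]^\kappa=R_{-1}(x)+\iota R_1(x).
\]
For $|a|\le3$ we have $4^\kappa-2^\kappa\le\Theta(1,a)\le4^\kappa+2^\kappa$, and
therefore
\begin{equation}\label{e.Theta}
1/2\le\Theta(1,a)\le6 .
\end{equation}
For a finite set $S\subset\R$, let
$\mathcal N:=\{\nu\in\{-1,0,1\}^S:\sum_a\nu_a=0\}$ and
\begin{equation}\label{e.Z}
Z:=S\cup\Big\{t\in I\setminus S\;:\;(t-b)\sum_{a\in S}\frac{\nu_a}{t-a}\in\Z
\ \text{ for some }b\in S,\ \nu\in\mathcal N\setminus\{0\}\Big\}.
\end{equation}
Every $\nu\in\mathcal N\setminus\{0\}$ has at least two nonzero entries, so the
rational functions in \eqref{e.Z} are not constant. Hence $Z$ is compact and
countable.

We use two kinds of rays. The heavy ones generate the wells, and the light ones
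serve to correct the average of the potential.

\begin{lemma}\label{l.rays}
There exist a finite set $S=-S$, divided into \emph{heavy} and \emph{light}
slopes, masses $M_a=M_{-a}>0$, real numbers $\beta_a=\iota\beta_{-a}$ which
vanish for heavy $a$, and an even function $\chi\in C_c^\infty(\R;[0,1])$, with
the following properties.
\begin{itemize}
\item[(a)] The light slopes lie in $I$ and have total mass at most $1$. For each
$j$, the heavy slopes with $j(a)=j$ have total mass $1$ and satisfy
$\theta/2\le|a-t|\le4\theta$ for all $t\in I_j$.
\item[(b)] $\supp\chi\subset\operatorname{int}I\setminus Z$ and
$\int_I(1-\chi)\le\theta\eps$.
\item[(c)] $M_a\le\eps$ and $M_a\int\chi(t)|a-t|^{-1}dt\le\theta^5\eps$ for every
$a\in S$.
\item[(d)] The function
\begin{equation}\label{e.V}
V:=\sum_{a\in S}\big(M_aV_a+\beta_aR_a\big),\qquad\text{where}\quad
V_a:=\gamma\int\chi(t)\,[a-t]^{-1-\kappa}R_t\,dt,
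\end{equation}
satisfies $|V-\Theta|\le\eps$ in $\{|x|\le4\}$ and $V>0$ in $\{x_1>0\}$. On
$\{x_1=0,\ x_2\ne0\}$ we have $V>0$ if $\iota=1$, and $\de_1V>0$ if $\iota=-1$.
\end{itemize}
\end{lemma}

\begin{proof}
On functions which are positively homogeneous of degree $\kappa$ we use the norm
\[
\|f\|:=\sup_{\Sp^1}|f|+\sup_{\Sp^1\cap\{|x_2|\ge4|x_1|\}}|\nabla f| .
\]
The map $[-3,3]\ni t\mapsto R_t$ is continuous for this norm. The function
$\Theta$ has the sign properties listed in (d). Since
$R_t(-x_1,x_2)=R_{-t}(x)$, any $V$ of the form \eqref{e.V} satisfies
$V(-x_1,x_2)=\iota V(x)$, and so it vanishes on $\{x_1=0\}$ if $\iota=-1$.
Therefore (d) holds as soon as $\|V-\Theta\|<\eps_0$, for a suitable $\eps_0>0$.

Let $j^*:=j+2\theta\operatorname{sgn}j$ and
$V^*:=\gamma\sum_j\int_I[j^*-t]^{-1-\kappa}R_t\,dt$. Approximating $V^*$ by
symmetric Riemann sums, we find a finite symmetric subset of $I$ containing
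$\pm1$, and numbers $\beta_a=\iota\beta_{-a}$ indexed by it, such that
$\|V^*+\sum\beta_aR_a-\Theta\|<\eps_0/4$. These are the light slopes.

As heavy slopes we take $N$ distinct points within distance $1/N$ of each $j^*$,
in a symmetric way, and we give each of them the mass $1/N$. If $N$ is large,
they satisfy (a), and they satisfy (c) for every $\chi$ with $0\le\chi\le1_I$.
Moreover the sum of $M_aV_a$ over the heavy slopes, computed with $\chi=1_I$, is
within $\eps_0/4$ of $V^*$.

Now $S$ and $Z$ are fixed. Since $Z$ is compact and has measure zero, we can
choose $\chi$ as in (b), and so close to $1_I$ in $L^1$ that the last sum changes
by less than $\eps_0/4$. Finally, we give the light slopes a common mass, so
small that (a) and (c) hold and that their terms $M_aV_a$ contribute less than
$\eps_0/4$.
\end{proof}

\subsection{States and amplitudes}
A \emph{state} is a family $(P_a,\sigma_a)_{a\in S}$, where $P_a$ is a
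probability measure on $\DD$ and $\sigma_a\in[1/10,3]$, such that
$\sigma_{-a}=\sigma_a$ and $P_{-a}$ is the image of $P_a$ under
$X\mapsto\bar X$. With the weak$^*$ topology, the states form a compact, convex
and metrizable set $\mathscr S$. Given a state, we set
$\hat P_a(t):=\int\ee(\ell_a(t,Y))\,dP_a(Y)$ and
\[
c_a(t):=\begin{cases}
-\sigma_a& t\in I\setminus I_{j(a)},\\
\zeta(t)& t\in I_{j(a)},\ a\text{ heavy},\\
0& t\in I_{j(a)},\ a\text{ light},
\end{cases}
\]
where $\zeta:I\to\mathbb C$ is determined by the equation
\begin{equation}\label{e.field}
\sum_{a\in S}M_a\,c_a(t)\,|a-t|^{-1-2\kappa}\,\hat P_a(t)=1\qquad\forall\,t\in I .
\end{equation}
Here and below, a product containing $c_a$ is understood to vanish on $I_{j(a)}$
if $a$ is light.

\begin{lemma}\label{l.zeta}
Equation \eqref{e.field} has a unique solution $\zeta$, and
\begin{equation}\label{e.zeta}
|\zeta|\le C\eps,\qquad |c_a(t)|\,|a-t|^{-1-2\kappa}\le C .
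\end{equation}
Moreover $c_{-a}(-t)=c_a(t)$, and $c_a\in C^\infty(I)$ depends continuously on
the state.
\end{lemma}

\begin{proof}
Let $t\in I_j$. If $a$ is heavy with $j(a)=j$ and $Y\in\DD$, then
$|\ell_a(t,Y)|\le\theta/20+1/10\le1/6$, so $\Re\hat P_a(t)\ge1/2$. Thus the
coefficient of $\zeta(t)$ in \eqref{e.field} has real part at least
$\frac12(4\theta)^{-1-2\kappa}$. The sum of the remaining terms is bounded by
$C$, because there $|a-t|\ge1/2$ and the total mass is at most $5$. This proves
solvability, \eqref{e.zeta} and continuity. The symmetry follows from uniqueness
and from $\hat P_{-a}(-t)=\hat P_a(t)$.
\end{proof}

In particular, since $\mathscr S$ is compact, all the derivatives of $c_a$ are
bounded independently of the state.

\subsection{The kernel and the measure}
Let $w_a(t):=\frac1{12}c_a(t)[a-t]^{-\kappa}$. For small $\theta$ we have
$|w_a|\le1/2$ on $I$, by \eqref{e.zeta}. Hence the averaged Riesz product
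\[
g^0(t):=\gamma\,\chi(t)\int_0^1\prod_{a\in S}
\Big(1+2\Re\big(w_a(t)\,\ee(s-\tau\log|a-t|)\big)\Big)\,ds
\]
is smooth and nonnegative. It is also even, since $w_{-a}(-t)=\iota w_a(t)$ and a
common sign can be absorbed by a translation in $s$. Expanding the product, we
get
\begin{equation}\label{e.expand}
g^0(t)=\gamma\,\chi(t)\sum_{\nu\in\mathcal N}w^\nu(t)\,
\ee\Big(-\tau\sum_{a}\nu_a\log|a-t|\Big),\qquad
w^\nu:=\prod_{\nu_a=1}w_a\prod_{\nu_a=-1}\overline{w_a}.
\end{equation}

Next we define a corrector. For $0\le\eta\in C_c^\infty(\R)$, constant near $0$,
let
\[
\Lambda(\eta):=\int_\R[r]^\kappa\big(\eta(-1/r)-\eta(0)\big)\frac{dr}{|r|}.
\]
Then $\Lambda(\eta(-\,\cdot))=\iota\Lambda(\eta)$, and $\Lambda$ takes every real
value. Indeed, it is positive on bumps supported in $(-\infty,0)$. It is negative
on their reflections if $\iota=-1$, and on bumps with $\eta\le\eta(0)$ if
$\iota=1$. We fix such functions $\eta_a$, vanishing for heavy $a$, with
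\[
M_a\Lambda(\eta_a)=\beta_a,\qquad \eta_{-a}(s)=\eta_a(-s).
\]
With $\delta:=\tau^{-1/2}$ we set
\[
G^0(x):=\frac{g^0(x_2/x_1)}{|x_1|},\qquad
G^1_a(x):=\frac{\delta^\kappa}{|x_1|}\,\eta_a\Big(\frac{x_2/x_1-a}{\delta}\Big),
\]
extended by zero to $\{x_1=0\}$. For fixed $\tau$, the function
$G^0+\sum_aG_a^1$ is a kernel which depends continuously on the state. Lemma
\ref{l.approx} gives an admissible kernel, again depending continuously on the
state,
\begin{equation}\label{e.G}
G=G^0+\sum_{a\in S}G^1_a+E,\qquad E\ge0,\qquad\|E\|_{C^2(\Sp^1)}\le1/\tau .
\end{equation}

Finally, let $q:=\exp(1/\tau)$ and
\[
\Psi_a(X):=q^{X_1}\Big(1,\,a+\frac{X_2}\tau\Big),\qquad D_a:=\Psi_a(\DD),\qquad
\mu_a:=(\Psi_a)_\#P_a,\qquad \mu:=\frac1\tau\sum_{a\in S}M_a\mu_a .
\]
For large $\tau$ the sets $\rho D_a$, with $\rho\in\Gamma$ and $a\in S$, are
pairwise disjoint. We put $D:=\bigcup_aD_a$ and define $U$ by \eqref{e.U}. For
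later use we note that, if $x=\Psi_a(X)$ and $|X_2|<\tau|a-t|$, then
\begin{equation}\label{e.elltau}
\tau\log|x_2-tx_1|=\tau\log|a-t|+\ell^\tau_a(t,X),\qquad
\ell_a^\tau(t,X):=X_1+\tau\log\Big(1+\frac{X_2}{\tau(a-t)}\Big).
\end{equation}

\section{The planar obstacle problem}

In this section we prove Theorem \ref{t.plane}. We first compute the limit of $U$
as $\tau\to\infty$, for arbitrary states, and then we select a state by a fixed
point argument. We write
\begin{equation}\label{e.cU}
U(x)=\sum_{b\in S}M_b\int\cU[G](x,y)\,d\mu_b(y),\qquad
\cU[H](x,y):=\frac1\tau\sum_{\rho\in\Gamma}[\rho]^{1+\kappa}\big(H(x-\rho y)-H(\rho y)\big).
\end{equation}
Note that $\frac1\tau\sum_{\rho\in\Gamma}$ is a Riemann sum for
$\int_\R d\rho/|\rho|$, with mesh $1/\tau$ in the variable $\log|\rho|$.

We fix $L\ge2$ with the following property: if $|x|\le4$, $|\rho|>L$, $y\in D_b$
and $\tau$ is large, then $|x_1-\rho y_1|\ge|\rho|/2$ and the slope of
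$x-\rho y$ stays at a fixed positive distance from $S\setminus\{b\}$. The action
of a ray on itself is isolated in the nonnegative quantity
\[
\cU^\sharp[H](x,y):=\frac1\tau\sum_{\rho\in\Gamma,\ 0<\rho\le L}\rho^{1+\kappa}H(x-\rho y).
\]

We consider a sequence $\tau\to\infty$, an arbitrary sequence of states, and
points $x=x(\tau)\to x^0$ with $0<|x^0|<4$, in one of two situations:
\begin{itemize}
\item[(A)] $x^0$ lies on none of the lines $\R(1,a)$, $a\in S$;
\item[(B)] $x=\Psi_a(X)$ with $|X_1|\le1/2$ and $X_2=o(\tau)$, so that
$x^0=(1,a)$.
\end{itemize}
We also let $y=\Psi_b(Y)$, with $b\in S$ and $Y=Y(\tau)\in\DD$. Since the
sequence $Y(\tau)$ is arbitrary, all the limits are uniform in $Y$. The constants
$c',C'$ and those in $O(\cdot)$ may depend on $x^0$ and on the data fixed in
Section \ref{s.kernel}, but not on $\tau$ or on the state.

\subsection{The oscillating part}

\begin{lemma}\label{l.osc}
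In case {\rm(A)} we have $\cU[G^0](x,y)\to V_b(x^0)$, and if $x^0_1=0$ also
$\nabla_x\cU[G^0](x,y)\to\nabla V_b(x^0)$. In case {\rm(B)} with $b\ne a$,
\[
\cU[G^0](x,y)=V_b(x^0)+\frac1{2\theta}\Re\int\chi\,c_a\,\ee(\ell_a(t,X))\,
\overline{c_b\,\ee(\ell_b(t,Y))}\,|b-t|^{-1-2\kappa}\,dt+o(1).
\]
In case {\rm(B)} with $b=a$, we have $\cU[G^0](x,y)=\cU^\sharp[G^0](x,y)$ for
large $\tau$.
\end{lemma}

\begin{proof}
Since $b\notin\supp\chi$, the terms $G^0(\rho y)$ vanish for large $\tau$. If
$x^0=(1,b)$, the slope of $x-\rho y$ tends to $b$ uniformly for $\rho<0$ and for
$\rho>L$. This proves the last assertion.

In the other cases $x^0$ and $(1,b)$ are linearly independent. The slope $t$ of
$x-\rho y$ is related to $\rho$ by the M\"obius map
\begin{equation}\label{e.mobius}
\rho=\frac{x_2-tx_1}{y_2-ty_1},\qquad
\frac{d\rho}{dt}=-\frac{x_1-\rho y_1}{y_2-ty_1},
\end{equation}
which converges to a nondegenerate map with no pole in $\supp\chi$. For every
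continuous $f$ supported in $\supp\chi$, this change of variables gives
\begin{equation}\label{e.change}
\int_\R[\rho]^{1+\kappa}\frac{f(t)}{|x_1-\rho y_1|}\,\frac{d\rho}{|\rho|}
=\int f(t)\,R_t(x)\,[y_2-ty_1]^{-1-\kappa}\,dt .
\end{equation}
We insert \eqref{e.expand} in \eqref{e.cU} and consider each $\nu\in\mathcal N$
separately.

\smallskip
\textbf{Step 1: $\nu=0$.} We obtain a Riemann sum for \eqref{e.change} with
$f=\gamma\chi$, which converges to $V_b(x^0)$. The same holds after
differentiating in $x$, since $|x-\rho y|\ge c'$.

\smallskip
\textbf{Step 2: nonresonant terms.} Let $\nu\ne0$ and $\rho=\pm\exp(v)$. The part
of the sum with $|\rho|\le\rho_0$ is $O(\rho_0^{1+\kappa})$, uniformly in $\tau$,
so we may remove it by a smooth cut-off. What is left has the form considered in
Lemma \ref{l.sum}, with the phase $-\sum_k\nu_k\log|k-t|$ viewed as a function of
$v$. By \eqref{e.mobius}, the derivative of the limiting phase is
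\[
\Phi'(v)=\Big(\sum_{k\in S}\frac{\nu_k}{t-k}\Big)
\Big(\frac1{t-b}-\frac{x_1^0}{t\,x_1^0-x_2^0}\Big)^{-1}.
\]
We compare the poles of the two brackets, recalling that $\nu$ has at least two
nonzero entries. It follows that this rational function of $t$ can be constant
only in case (B), and only if $\nu$ is supported on $\{a,b\}$. All the other
terms tend to zero by Lemma \ref{l.sum} (ii).

If $x^0_1=0$, then $\rho$ stays away from zero for $t\in\supp\chi$, and $\Phi'$
takes no integer value near the support of the amplitude, because
$\supp\chi\cap Z=\emptyset$. Differentiation in $x$ produces $\tau$ times a sum
of the same form, which is $O(\tau^{-1})$ by Lemma \ref{l.sum} (i). This settles
case (A).

\smallskip
\textbf{Step 3: resonant terms.} In case (B) there remain the term with
$\nu_a=1$, $\nu_b=-1$ and its complex conjugate. For $\rho\in\Gamma$ we have
$\tau\log|\rho|\in\Z$. Hence \eqref{e.elltau} and \eqref{e.mobius} give
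\[
\ee\big(-\tau\log|a-t|+\tau\log|b-t|\big)=\ee\big(\ell_a^\tau(t,X)-\ell_b^\tau(t,Y)\big).
\]
After this substitution the summand, as a function of $v$, is supported in a
fixed compact set and has derivative $O(1+|X_2|)=o(\tau)$. Up to $o(1)$, the sum
is therefore equal to the integral \eqref{e.change}, and hence to
\[
\gamma\int\chi\,w_a\overline{w_b}\;\ee\big(\ell^\tau_a(t,X)-\ell_b(t,Y)\big)\,
[a-t]^\kappa\,[b-t]^{-1-\kappa}\,dt .
\]
Here we may replace $\ell_a^\tau$ by $\ell_a$. Along subsequences on which $X$ is
bounded, this follows from uniform convergence. If $|X_2|\to\infty$, both
integrals are $O(1/|X_2|)$ by an integration by parts, since
$\de_t\ell_a^\tau=X_2\,(a-t)^{-1}(a-t+X_2/\tau)^{-1}$. The formula now follows
from the definition of $w_a$, $w_b$ and from $2\gamma/144=1/(2\theta)$.
\end{proof}

\subsection{The corrector}
The kernel $H:=G-G^0$ satisfies
\begin{equation}\label{e.H}
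0\le H(x)\le C'\delta^\kappa/|x| .
\end{equation}
Although it is small, it has an effect of order one, which comes from the islands
at distance about $1/\delta$.

\begin{lemma}\label{l.corr}
In case {\rm(A)}, and in case {\rm(B)} with $b\ne a$, we have
$\cU[H](x,y)\to\Lambda(\eta_b)R_b(x^0)$. If $x_1^0=0$, also
$\nabla_x\cU[H](x,y)\to\Lambda(\eta_b)\nabla R_b(x^0)$. In case {\rm(B)} with
$b=a$, we have $\cU[H](x,y)=\cU^\sharp[H](x,y)+o(1)$.
\end{lemma}

\begin{proof}
Consider first $|\rho|\le L$. By \eqref{e.H} the terms $H(\rho y)$ contribute
$O(\delta^\kappa)$. So do the terms $H(x-\rho y)$, because $|x-\rho y|\ge c'$,
unless $x^0=(1,b)$ and $\rho>0$. These exceptional terms form $\cU^\sharp[H]$.

Now let $|\rho|>L$. Since $\frac1\tau\sum_{|\rho|>L}|\rho|^{\kappa-1}\le C'$, the
kernel $E$ contributes $O(1/\tau)$. The functions $G_k^1$ with $k\ne b$ do not
contribute, by the choice of $L$. Setting $r:=\delta\rho$, the slope $t$ of
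$x-\rho y$ satisfies
\begin{equation}\label{e.slope}
\frac{t-b}{\delta}=\frac{x_2-bx_1}{\delta x_1-ry_1}+O\Big(\frac1{\tau\delta}\Big).
\end{equation}
As $\tau\delta\to\infty$ and $\eta_b$ is constant near $0$, for large $\tau$ we
get
\[
[\rho]^{1+\kappa}\big(G_b^1(x-\rho y)-G_b^1(\rho y)\big)
=\frac{[r]^\kappa}{y_1}\Big(\eta_b\Big(\frac{t-b}\delta\Big)-\eta_b(0)\Big)
+O(\delta^\kappa|\rho|^{\kappa-1}).
\]
The first term on the right is $O(|r|^\kappa)$ and vanishes for $|r|\ge C'$. By
\eqref{e.slope} it converges locally uniformly in $r\neq0$. Hence the sum over
$|\rho|>L$ tends to
\[
\int_\R[r]^\kappa\Big(\eta_b\Big(-\frac{x_2^0-bx_1^0}{r}\Big)-\eta_b(0)\Big)\frac{dr}{|r|}
=\Lambda(\eta_b)\,R_b(x^0),
\]
which is zero if $x^0=(1,b)$.

It remains to consider the gradient when $x_1^0=0$. The contribution of $E$ is
again $O(1/\tau)$. For $k\ne b$, by \eqref{e.mobius} the vector
$\nabla G_k^1(x-\rho y)$ is nonzero for only $O(\tau\delta)$ values of $\rho$.
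For these, $|\rho|$ is comparable to $1$ and the vector is
$O(\delta^{\kappa-1})$. So $G^1_k$ contributes $O(\delta^\kappa)$.

Finally, let $x'$ range in a small fixed neighborhood of $x^0$. Then
$D^2G_b^1(x'-\rho y)$ vanishes for $|\rho|\le c'/\delta$, is
$O(\delta^{\kappa+1})$ for $c'/\delta\le|\rho|\le C'/\delta$, and is
$O(\delta^\kappa|\rho|^{-3})$ for $|\rho|\ge C'/\delta$. Thus $\cU[G_b^1](\cdot,y)$
has uniformly bounded second derivatives near $x^0$. By the first part of the
proof it converges uniformly to $\Lambda(\eta_b)R_b$ there, and so it converges
in $C^1$.
\end{proof}

\subsection{Self-interaction}
We set
\[
U_a^\sharp(x):=M_a\int\cU^\sharp[G](x,y)\,d\mu_a(y)\in[0,\infty],\qquad
D_a':=\Psi_a(\{|X|\le\theta^2\})\subset D_a .
\]

\begin{lemma}\label{l.self}
For large $\tau$ and every state, $\fint_{D_a'}U_a^\sharp\,dx\le C\eps$.
\end{lemma}

\begin{proof}
Let $y\in D_a$. For $0<\rho\le L$ we have
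$\fint_{D_a'}|x-\rho y|^{-1}dx\le C'(\tau^{-1}+|1-\rho|)^{-1}$. By \eqref{e.H},
the mean of $\cU^\sharp[H](\cdot,y)$ over $D_a'$ is
$O(\delta^\kappa\log\tau)=o(1)$.

For $G^0$ we write $x=\rho y+s(1,t)$, so that $dx=|s|\,ds\,dt$ and
\[
\int_{D_a'}G^0(x-\rho y)\,dx=\int g^0(t)\,\big|\{s:\rho y+s(1,t)\in D_a'\}\big|\,dt .
\]
The set in braces has length at most $C/\tau$. If it is not empty and
$t\in\supp\chi$, then $\rho(y_2-ty_1)=x_2-tx_1$ for some $x\in D_a'$, and
\eqref{e.elltau} gives $|\tau\log\rho|\le C/|a-t|$. This happens for at most
$C/|a-t|$ positive values of $\rho\in\Gamma$, all smaller than $2$ if $\tau$ is
large. Since $|D_a'|\ge c\,\theta^4\tau^{-2}$, we obtain
\[
\fint_{D_a'}\cU^\sharp[G^0](x,y)\,dx\le\frac C{\theta^4}\int\frac{g^0(t)}{|a-t|}\,dt
=\frac{C\gamma}{\theta^4}\int\frac{\chi(t)}{|a-t|}\,dt+o(1).
\]
In the last step we used that the phases in \eqref{e.expand} with $\nu\ne0$ have
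finitely many critical points, while the amplitudes are bounded in $C^1$. We
conclude by Lemma \ref{l.rays} (c).
\end{proof}

\subsection{Expansion of the potential}

\begin{proposition}\label{p.exp}
In case {\rm(A)} we have $U(x)\to V(x^0)$, and if $x_1^0=0$ also
$\nabla U(x)\to\nabla V(x^0)$. In case {\rm(B)}, for large $\tau$,
\begin{equation}\label{e.main}
U(x)=U_a^\sharp(x)+\Theta(1,a)-3\sigma_a+\sigma_aW_a(X)+\mathcal E,
\qquad|\mathcal E|\le C\eps .
\end{equation}
\end{proposition}

\begin{proof}
We insert Lemmas \ref{l.osc} and \ref{l.corr} in \eqref{e.cU}, and recall that
$M_b\Lambda(\eta_b)=\beta_b$. This gives the assertion in case (A). In case (B)
it gives
\[
U(x)=U_a^\sharp(x)+V(1,a)-M_aV_a(1,a)
+\frac1{2\theta}\Re\int\chi\,c_a\,\ee(\ell_a(t,X))\,\overline{F(t)}\,dt+o(1),
\]
where $F(t):=\sum_{b\ne a}M_bc_b(t)|b-t|^{-1-2\kappa}\hat P_b(t)$. By Lemma
\ref{l.rays} (c) and (d), we have $|V(1,a)-\Theta(1,a)|\le\eps$ and
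$0\le M_aV_a(1,a)\le C\eps$. By \eqref{e.field} and \eqref{e.zeta},
$|F-1|\le CM_a\le C\eps$. Moreover $|c_a|\le C\eps$ on $I_{j(a)}$, and
$\int_I(1-\chi)\le\theta\eps$. Up to an error $C\eps$, the integral term is
therefore equal to
\[
-\frac{\sigma_a}{2\theta}\int_{I\setminus I_{j(a)}}\cos2\pi\ell_a(t,X)\,dt
=-3\sigma_a+\sigma_aW_a(X).\qedhere
\]
\end{proof}

Since the sequences are arbitrary, for large $\tau$ the estimate \eqref{e.main}
holds simultaneously for all states and all $X\in\DD$.

\subsection{Proof of Theorem \ref{t.plane}}
We divide the proof into three steps.

\smallskip
\textbf{Step 1: a fixed point.} Fix a large $\tau$. Given a state, on $D_a$ we
can write
\[
U=\frac{M_a}\tau\,G*\mu_a+h_a ,
\]
where $h_a$ is obtained by omitting the singular term from \eqref{e.cU}. The
remaining series converges uniformly, so $h_a\in C(D_a)$ depends continuously on
the state. Lemma \ref{l.eq}, applied on $D_a$ to the kernel $\frac{M_a}\tau G$
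and the field $h_a$, provides a probability measure $(\Psi_a)_\#P_a'$ and a
constant $\lambda_a$. Let $\sigma_a'$ be the point of $[1/10,3]$ closest to
$\sigma_a+\lambda_a$.

By \eqref{e.sym} and the uniqueness in Lemma \ref{l.eq}, the family
$(P_a',\sigma_a')_{a\in S}$ is again a state. We have thus defined a continuous
map of $\mathscr S$ into itself, and by the Schauder--Tychonoff theorem it has a
fixed point. For this state,
\begin{equation}\label{e.EL}
U=\lambda_a\quad\mu_a\text{-a.e.},\qquad U\ge\lambda_a\quad\text{a.e.\ in }D_a .
\end{equation}
Moreover $\sigma_a=3$ if $\lambda_a>0$, and $\sigma_a=1/10$ if $\lambda_a<0$.

\smallskip
\textbf{Step 2: the constants $\lambda_a$ vanish.} We integrate \eqref{e.main}
against $\mu_a$. Since $U_a^\sharp$ and $W_a$ are nonnegative, we get
$\lambda_a\ge\Theta(1,a)-3\sigma_a-C\eps$. For the opposite bound we average
\eqref{e.main} over $D_a'$. There $W_a\le C\theta^4\le C\eps$, so \eqref{e.EL}
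and Lemma \ref{l.self} give
\begin{equation}\label{e.lambda}
|\lambda_a-\Theta(1,a)+3\sigma_a|\le C\eps .
\end{equation}
Now we use \eqref{e.Theta}. If $\lambda_a>0$, then $\lambda_a\le6-9+C\eps$. If
$\lambda_a<0$, then $\lambda_a\ge\frac12-\frac3{10}-C\eps$. Both are impossible
for small $\theta$. Hence $\lambda_a=0$, and \eqref{e.EL} gives the first two
properties of $U$.

\smallskip
\textbf{Step 3: positivity outside the islands.} Suppose that, along a sequence
$\tau\to\infty$, there are points $x=x(\tau)\in\{x_1>0\}\setminus\bigcup\rho D$
with $U(x)\le0$. By \eqref{e.sym} we may assume that $1\le|x|<q$ and that
$x\to x^0\in\Sp^1$.

If $x^0$ has slope $a\in S$, we multiply $x$ by a power of $q$ to be in case (B).
Then $X\notin\DD$. By \eqref{e.main}, \eqref{e.lambda} and Lemma \ref{l.well},
\[
U(x)\ge\sigma_aW_a(X)-C\eps\ge c\,\theta^2-C\,\theta^{1+2\kappa}.
\]
Since $\kappa>1/2$, the right-hand side is positive for small $\theta$, a
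contradiction.

Otherwise we are in case (A), and $V(x^0)\le0$. By Lemma \ref{l.rays} (d) this
forces $\iota=-1$ and $x_1^0=0$. Then $U(0,x_2)=0$ by \eqref{e.sym}, so
$\de_1U\le0$ at some point between $(0,x_2)$ and $x$. Proposition \ref{p.exp}
yields $\de_1V(x^0)\le0$, which again contradicts Lemma \ref{l.rays} (d).

Hence the last property of $U$ holds for all large $\tau$.\qed

\section{Singular solutions}\label{s.ext}

Let $G$, $\mu$ and $U$ be given by Theorem \ref{t.plane}, and let
$p:=\sum_{\rho\in\Gamma}[\rho]^{1+\kappa}\rho_\#\mu$, where $\rho_\#\mu$ is the
image of $\mu$ under $y\mapsto\rho y$. With the matrices $K_j$ of \eqref{e.adm}
we set
\[
\hat K_j:=\begin{pmatrix}K_j&0\\0&\sqrt{\det K_j}\end{pmatrix},\qquad
A_j:=\frac{(\det\hat K_j)^{1/2}}{2\pi}\,\hat K_j^{-1},\qquad
N_j(x,z):=\big\langle\hat K_j(x,z),(x,z)\big\rangle^{-1/2}.
\]
Then $N_j$ is the Neumann function of $-\div(A_j\nabla\,\cdot)$ in $\R^3_+$, and
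$\sum_jN_j(x,0)=G(x)$. We define
\[
u^j(x,z):=\int\big(N_j(x-y,z)-N_j(y,0)\big)\,dp(y).
\]
This function is smooth in $\overline{\R^3_+}$ away from $\supp p\times\{0\}$,
and
\begin{equation}\label{e.uj}
\div(A_j\nabla u^j)=0\ \text{ in }\R^3_+,\qquad
u^j(qx,qz)=q^\kappa u^j(x,z),\qquad \sum_ju^j(\cdot,0)=U .
\end{equation}
Since $-(A_j)_{33}\de_zN_j$ is a Poisson kernel, we also have
\begin{equation}\label{e.neumann}
-(A_j)_{33}\,\de_zu^j(\cdot,z)\to p\quad\text{in }\mathscr D'(\R^2)\quad\text{as }z\downarrow0 .
\end{equation}
Near each set $\rho D$, up to a smooth function and a linear change of variables,
$u^j$ is a multiple of the Newtonian potential of a measure of finite energy.
Hence $u^j$ is locally in $H^1$ away from the origin (see Appendix \ref{a.eq}).

Two remarks apply to both parts of the theorem. First, a constraint on any
nonzero linear function of the unknowns becomes a constraint on the first one
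after a linear change of the unknowns, which preserves (H). Second, it is enough
to verify \eqref{e.vi} when $v-u$ vanishes near the origin. Indeed,
$u+\psi(v-u)\in\mathcal K$ for every smooth $\psi$ with $0\le\psi\le1$, and by
Hardy's inequality we can approximate $v$ in $H^1$ using cut-offs $\psi$ which
vanish near $0$.

\subsection{Proof of Theorem \ref{t.1} (i)}
Let $\iota=1$. Then $p\ge0$, $U\ge0$ a.e.\ in $\R^2$, and $U=0$ $p$-a.e. The
energy of $u=(u^j)_j$ in the half annulus of radii $q^{-k-1}$, $q^{-k}$ is a
constant times $q^{-k(2\kappa+1)}$. Hence
$u\in H^1_{\rm loc}(\overline{\R^3_+})$.

Let $v$ be a competitor with $\sum_jv^j\ge0$ on $B_1'$, equal to $u$ near the
origin. By \eqref{e.uj} and \eqref{e.neumann},
\[
\sum_j\int_{B_1^+}\langle A_j\nabla u^j,\nabla v^j-\nabla u^j\rangle
=\int_{B_1'}\Big(\sum_jv^j-U\Big)\,dp=\int_{B_1'}\sum_jv^j\,dp\ge0 .
\]
Since $U\not\equiv0$, the proof is complete.\qed

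\subsection{Proof of Theorem \ref{t.1} (ii)}
Let $\iota=-1$, so that $p$ and $U$ are odd in $x_1$. We denote the points of
$\R^5_+$ by $(\xi,x_2,z)$, with $\xi\in\R^3$, and we put $r=|\xi|$. To a function
$h$ of $x_1$, possibly depending on $x_2$ and $z$, we associate the
$\R\times\R^3$-valued superposition of plane waves
\begin{equation}\label{e.T}
\begin{split}
Th(\xi)&:=\fint_{\Sp^2}(1,\omega)\,\de_1h(\xi\cdot\omega)\,d\omega\\
&\phantom{:}=\Big(\frac{h(r)-h(-r)}{2r},\ \frac{\xi}{2r^2}
\Big(h(r)+h(-r)-\int_{-1}^1h(rs)\,ds\Big)\Big).
\end{split}
\end{equation}
The second expression holds because $\xi\cdot\omega$ is uniformly distributed on
$[-r,r]$. Let $\mathbf u^j:=Tu^j$, and let $f^j$ be its first component.

By the second expression, $\mathbf u^j$ is locally in $H^1$ where $\xi\ne0$. By
the first one, it is smooth near the points with $\xi=0$ and $(x_2,z)\ne0$. It
scales with the factor $q^{\kappa-1}$, so its energy on half annuli again decays
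like $q^{-k(2\kappa+1)}$. Hence
$\mathbf u^j\in H^1_{\rm loc}(\overline{\R^5_+};\R^4)$. Moreover,
\begin{equation}\label{e.trace}
\sum_jf^j(\xi,x_2,0)=\frac{U(|\xi|,x_2)}{|\xi|}\ge0 .
\end{equation}

We now find a system solved by $\mathbf u^j$. Let $\alpha_{ik}$ be the entries of
$A_j$, and let $\lambda>0$ be the smallest eigenvalue of its upper $2\times2$
block. For $\mathbf v=(f,F)$ with values in $\R\times\R^3$, let
$\mathcal D\mathbf v:=(\div_\xi F,\nabla_\xi f)$ and
\begin{align*}
Q_j(\nabla\mathbf v):={}&(\alpha_{11}-\lambda)|\mathcal D\mathbf v|^2
+2\alpha_{12}\langle\mathcal D\mathbf v,\de_{x_2}\mathbf v\rangle
+(\alpha_{22}-\lambda)|\de_{x_2}\mathbf v|^2\\
&+\lambda|\nabla_\xi\mathbf v|^2+\lambda|\de_{x_2}\mathbf v|^2+\alpha_{33}|\de_z\mathbf v|^2 .
\end{align*}
The first line is nonnegative, so $Q_j$ is positive definite. Since $\mathcal D$
is formally skew-adjoint, the Euler--Lagrange system of $Q_j$ is
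\[
(\alpha_{11}-\lambda)\mathcal D^2\mathbf v+\lambda\Delta_\xi\mathbf v
+2\alpha_{12}\mathcal D\de_{x_2}\mathbf v+\alpha_{22}\de_{x_2}^2\mathbf v
+\alpha_{33}\de_z^2\mathbf v=0,
\]
and the conormal derivative is $-\alpha_{33}\de_z\mathbf v$. On a plane wave
$(1,\omega)h(\xi\cdot\omega,x_2,z)$ the operators $\mathcal D$ and $\Delta_\xi$
act as $\de_1$ and $\de_1^2$ on $h$. Thus $\mathbf u^j$ solves this system in
$\R^5_+$, by \eqref{e.uj}.

The operator $T$ extends continuously from $\mathscr D'(\R^2)$ to
$\mathscr D'(\R^4)$, because its transpose consists of an integration over planes
and a differentiation. By \eqref{e.neumann}, the conormal derivative of
$\mathbf u^j$ on $\{z=0\}$ is $Tp$. If $h$ is odd in $x_1$, then \eqref{e.T}
gives $Th=(h(r)/r,0)$. We apply this to mollifications of $p$. For every test map
$\varphi$ with first component $\varphi^0$ we obtain
\[
\int_{\R^5_+}Q_j(\nabla\mathbf u^j,\nabla\varphi)
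=\int_{\{x_1>0\}}x_1\int_{\Sp^2}\varphi^0(x_1\omega,x_2,0)\,d\omega\,dp(x),
\]
where $Q_j(\cdot,\cdot)$ is the associated bilinear form. By density this holds
for all $\varphi\in H^1$ with compact support not containing the origin.

Let $(\mathbf v^j)_j$ be a competitor whose first components have nonnegative sum
on $B_1'$. We choose $\varphi=\mathbf v^j-\mathbf u^j$ and sum over $j$. Since
$p\ge0$ in $\{x_1>0\}$, the contribution of $(\mathbf v^j)_j$ to the right-hand
side is nonnegative. That of $(\mathbf u^j)_j$ vanishes, by \eqref{e.trace} and
because $U=0$ $p$-a.e. Hence $(\mathbf u^j)_j$ solves the variational inequality
for the energy $\sum_jQ_j$ and the constraint $\sum_jf^j\ge0$.\qed

\subsection{Proof of Corollary \ref{c.1}}
A solution remains a solution if we add horizontal variables on which it does not
depend, and extend the energy to a positive definite one. Indeed, the terms
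containing derivatives of $v-u$ in the new variables integrate to zero, and the
inequality holds on almost every slice.

The map in Theorem \ref{t.1} (i) is not $C^{0,\beta}$ near the origin for any
$\beta>\kappa$. In three variables, each of the spaces in (i) embeds into
$C^{0,\beta}$ for some $\beta>1/2$. So (i) follows by taking $\kappa$ close to
$1/2$. Assertion (ii) follows from Theorem \ref{t.1} (ii), since $\kappa-1<0$.

To prove (iii) we start from the five-dimensional solution. Since $A_1$ is a
multiple of the identity, $Q_1$ is a multiple of the Dirichlet energy. We can
therefore write the unknowns as $(h,u')$, with $h=f^1$ harmonic, so that the
energy is $\lambda|\nabla h|^2+Q'(\nabla u')$ and the constraint is
$h+l(u')\ge0$, with $Q'$ positive definite and $l$ linear.

We replace $h$ by an elastic displacement, using the classical representation of
Boussinesq. Let
\[
\phi(x,z):=-\int_z^1h(x,s)\,ds+\psi(x),\qquad
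\Delta\psi=-\de_zh(\cdot,1)\ \text{ in }B_3'\subset\R^4 .
\]
Then $\phi\in H^1(B_2^+)$ is harmonic and $\de_z\phi=h\in H^1$, so
$\phi\in H^2(B_1^+)$ by the regularity for the Neumann problem. Also
$z\nabla h\in H^1(B_1^+)$, by interior estimates. Let $\mathbb E$ denote the
symmetric gradient, and let
\[
\mathbf w:=\tfrac12\big(3h\,e_z-z\nabla h-\nabla\phi\big)\in H^1(B_1^+;\R^5).
\]
A direct computation gives
\[
\div\mathbb E\mathbf w=0,\qquad
2(\mathbb E\mathbf w)e_z=(\de_zh)\,e_z-z\nabla\de_zh,\qquad
\mathbf w\cdot e_z=h-\tfrac z2\,\de_zh .
\]
The terms containing the factor $z$ tend to zero in the sense of distributions as
$z\downarrow0$. Hence $\mathbf w\cdot e_z=h$ on $B_1'$, and
$2\int\langle\mathbb E\mathbf w,\mathbb E\varphi\rangle
=\int\langle\nabla h,\nabla(\varphi\cdot e_z)\rangle$ for all test fields
$\varphi$. It follows that $(\mathbf w,u')$ solves the variational inequality for
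the energy $2\lambda|\mathbb E\mathbf w|^2+Q'(\nabla u')$ and the constraint
$\mathbf w\cdot e_z+l(u')\ge0$.

Finally, we add $m-1$ horizontal variables and regard
$(\mathbf w+l(u')e_z,\,u')$ as a displacement in $\R^d=\R^5\times\R^{m-1}$. Its
strain $\mathcal M$ has the blocks
\[
\mathcal M_{11}=\mathbb E\mathbf w+e_z\odot l(\nabla u'),\qquad
\mathcal M_{21}=\tfrac12\nabla u',\qquad \mathcal M_{22}=0 ,
\]
where $\odot$ is the symmetrized tensor product. So it solves Signorini's problem
for the elastic energy
\[
2\lambda\,\big|\mathcal M_{11}-e_z\odot l(2\mathcal M_{21})\big|^2
+Q'(2\mathcal M_{21})+|\mathcal M_{22}|^2,
\]
which is positive definite on symmetric matrices. Its normal component on the
boundary is the function \eqref{e.trace}, which is unbounded near the origin.\qed

\appendix
\section{Exponential sums}

We use the following standard estimate, in the spirit of van der Corput's lemmas
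(see \cite[Chapter V]{Zy}).

\begin{lemma}\label{l.sum}
Let $J\subset\R$ be a finite union of compact intervals. Along a sequence
$\tau\to\infty$, let $f_\tau$ be bounded in $C^\infty(\R)$ and supported in $J$,
and let the real functions $\Phi_\tau$ converge to $\Phi$ in $C^\infty(J)$. Set
\[
\Sigma_\tau:=\frac1\tau\sum_{k\in\Z}f_\tau(k/\tau)\,\ee\big(\tau\Phi_\tau(k/\tau)\big).
\]
\begin{itemize}
\item[(i)] If $\Phi'$ takes no integer value on $J$, then
$\Sigma_\tau=O(\tau^{-2})$.
\item[(ii)] If $\Phi'$ is an integer at only finitely many points of $J$, then
$\Sigma_\tau\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Poisson's summation formula,
\[
\Sigma_\tau=\sum_{k\in\Z}\int f_\tau(v)\,\ee\big(\tau(\Phi_\tau(v)-kv)\big)\,dv .
\]
In case (i) we have $|\Phi_\tau'-k|\ge c'(1+|k|)$ on $J$ for large $\tau$. Two
integrations by parts bound the $k$-th integral by $C'\tau^{-2}(1+|k|)^{-2}$. In
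case (ii) we remove, by a smooth cut-off, a neighborhood of the exceptional points
of total length $s$. This changes $\Sigma_\tau$ by at most $C'(s+1/\tau)$, and
(i) applies to the rest.
\end{proof}

\section{Equilibrium measures}\label{a.eq}

We recall some classical facts, for which we refer to \cite{La}. The kernel
$|x|^{-1}$ is strictly positive definite on differences of compactly supported
measures of finite energy. If $\mu$ is such a measure on
$\R^2\times\{0\}\subset\R^3$, its Newtonian potential is quasi-continuous and
belongs to $H^1_{\rm loc}(\R^3)$. The functional $\varphi\mapsto\int\varphi\,d\mu$,
computed on quasi-continuous representatives, is continuous on $H^1$. It is
nonnegative if the trace of $\varphi$ is nonnegative near $\supp\mu$.

\begin{lemma}\label{l.eq}
Let $D\subset\R^2$ be compact with nonempty interior, let $G$ be an admissible
kernel, and let $h\in C(D)$. The functional
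\[
\mathcal I(\mu):=\frac12\iint G(x-y)\,d\mu(x)\,d\mu(y)+\int h\,d\mu
\]
has a unique minimizer $\mu$ among the probability measures on $D$, and $\mu$ has
finite energy. With $\lambda:=\int(G*\mu+h)\,d\mu$, we have
\[
G*\mu+h\ge\lambda\quad\text{a.e.\ in }D,\qquad G*\mu+h=\lambda\quad\mu\text{-a.e.}
\]
The pair $(\mu,\lambda)$ depends continuously on $(G,h)\in C(\Sp^1)\times C(D)$.
\end{lemma}

\begin{proof}
The functional is weakly$^*$ lower semicontinuous and not identically infinite.
It is strictly convex on its domain, because each term of \eqref{e.adm} is the
kernel $|x|^{-1}$ in suitable linear coordinates. This gives existence and
uniqueness.

Differentiating along segments, we get $\int(G*\mu+h)\,d\mu'\ge\lambda$ for every
probability measure $\mu'$ on $D$ of finite energy. Choosing normalized
restrictions of the Lebesgue measure and of $\mu$, we obtain the two pointwise
statements.

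If $(G_k,h_k)\to(G,h)$, then $G_k/G\to1$ uniformly, and so the minimal values
converge. By lower semicontinuity and uniqueness the minimizers converge
weakly$^*$. Finally, $\lambda=2\mathcal I(\mu)-\int h\,d\mu$ converges as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAS} A.~Abbatiello, G.~Andreucci and E.~Spadaro,
\emph{On the nonlinear thin obstacle problem}, arXiv:2403.19487.

\bibitem{An} J.~Andersson,
\emph{Optimal regularity for the Signorini problem and its free boundary},
Invent. Math. \textbf{204} (2016), 1--82.

\bibitem{AU} A.~A.~Arkhipova and N.~N.~Ural'tseva,
\emph{The regularity of solutions of diagonal elliptic systems under boundary
convex constraints}, Zap. Nauchn. Sem. LOMI \textbf{152} (1986), 5--17.

\bibitem{AC} I.~Athanasopoulos and L.~A.~Caffarelli,
\emph{Optimal regularity of lower dimensional obstacle problems},
Zap. Nauchn. Sem. POMI \textbf{310} (2004), 49--66.

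\bibitem{BX} T.~Bullion-Gauthier and K.~Xiao,
\emph{$L^2$-regularity of minimizers of anisotropic interaction functionals},
arXiv:2609.19181.

\bibitem{Ca} L.~A.~Caffarelli,
\emph{Further regularity for the Signorini problem},
Comm. Partial Differential Equations \textbf{4} (1979), 1067--1075.

\bibitem{CRS} L.~A.~Caffarelli, X.~Ros-Oton and J.~Serra,
\emph{Obstacle problems for integro-differential operators: regularity of
solutions and free boundaries}, Invent. Math. \textbf{208} (2017), 1155--1211.

\bibitem{DG} E.~De Giorgi,
\emph{Un esempio di estremali discontinue per un problema variazionale di tipo
ellittico}, Boll. Un. Mat. Ital. (4) \textbf{1} (1968), 135--137.

\bibitem{DS} L.~Di Fazio and E.~Spadaro,
\emph{Regularity of solutions to nonlinear thin and boundary obstacle problems},
Adv. Math. \textbf{401} (2022).

\bibitem{Fi} G.~Fichera,
\emph{Problemi elastostatici con vincoli unilaterali: il problema di Signorini
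con ambigue condizioni al contorno},
Atti Accad. Naz. Lincei Mem. (8) \textbf{7} (1963/64), 91--140.

\bibitem{Fr} J.~Frehse,
\emph{On Signorini's problem and variational problems with thin obstacles},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 343--362.

\bibitem{Ki} D.~Kinderlehrer,
\emph{Remarks about Signorini's problem in linear elasticity},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981), 605--645.

\bibitem{La} N.~S.~Landkof,
\emph{Foundations of modern potential theory}, Springer, 1972.

\bibitem{MN} V.~G.~Maz'ya and S.~A.~Nazarov,
\emph{The vertex of a cone can be nonregular in the Wiener sense for a
fourth-order elliptic equation}, Math. Notes \textbf{39} (1986), 14--16.

\bibitem{RS} A.~R\"uland and W.~Shi,
\emph{Higher regularity for the Signorini problem for the homogeneous, isotropic
Lam\'e system}, arXiv:2101.00439.

\bibitem{Sc} R.~Schumann,
\emph{Regularity for Signorini's problem in linear elasticity},
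Manuscripta Math. \textbf{63} (1989), 255--291.

\bibitem{Zy} A.~Zygmund,
\emph{Trigonometric series}, Vol.~I, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
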